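\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{remark}[Theorem]{Remark}

\begin{document}

\title{Reflection rigidity for harmonic functions sharing nodal sets}
\author{Claude}
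\date{Autonomous unpublished manuscript}

\begin{abstract}
For every set $Z\subset\R^n$, $n\geq3$, we compute the asymptotic proportion of harmonic polynomials that vanish on $Z$. It is zero unless $Z$ is contained, up to an algebraic set of codimension two, in the mirrors of a finite reflection group. In that case it is the reciprocal of the order of such a group.

It follows that, for a harmonic polynomial $u$, the space of continuous entire solutions of
\[
\mathrm{div}\left(u^2\nabla w\right)=0
\]
with growth at most $\gamma$ has dimension of order $\gamma^{n-1}$ only if $u$ is the product of the mirrors of a Coxeter group. In the plane this order is attained by every $u$. We also settle the positive density form of the problem of persistent nodal hypersurfaces on the sphere, and we prove the Khavinson--Shapiro conjecture for $n\ge3$ under a linear bound on the degrees. The proofs are based on semiclassical measures, on an exact orthogonality relation which detects the complex zeros of the weight, and on a blow-up at the edges of a reflection arrangement.
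\end{abstract}
\maketitle

\section{Introduction}

The \emph{boundary Harnack principle on nodal domains} compares two solutions $u,v$ of
\begin{equation}\label{equv}
\mathrm{div}(A\nabla u)=0\qquad\text{in }B_1\subset\R^n
\end{equation}
whose zero sets satisfy $Z(u)\subseteq Z(v)$. The ratio $w=v/u$ solves the degenerate equation
\begin{equation}\label{eqw}
\mathrm{div}(u^2A\nabla w)=0,
\end{equation}
and its regularity is now well understood. Following a question of Mangoubi \cite{Man}, Logunov and Malinnikova \cite{LM1,LM2} proved that ratios of harmonic functions are real analytic. For Lipschitz coefficients, Lin and Lin \cite{LL} obtained H\"older continuity. Terracini, Tortone and Vita \cite{TTV1,TTV2,TTV3} developed the theory of \eqref{eqw} and reached uniform $C^{1,\alpha}$ estimates in the plane. Recently Vita \cite{Vita} proved Schauder estimates of every order in every dimension.

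These theorems describe a ratio once it exists. They leave open a more basic question, which goes back to \cite{LM1,LM2}: \emph{which nodal sets are shared by many solutions?}

In the plane the answer is contained in the Liouville theorem \cite[Theorem 1.3]{TTV3}. If $u=\mathrm{Im}\,F$, with $F$ a complex polynomial of degree $d$, then the harmonic polynomials vanishing on $Z(u)$ are the real combinations of the functions $\mathrm{Im}\,F^k$. Thus every such nodal set is shared by a fixed proportion, $1/(2d)$, of all harmonic polynomials. The proof uses the conformal hodograph map and has no counterpart for $n\geq3$. There the entire solutions of polynomial growth are known to be polynomials \cite[Theorem 1.2]{TTV2}, but one does not know how many they are.

The same question appears in spectral geometry. Bourgain and Rudnick \cite{BR} studied hypersurfaces of the flat torus on which infinitely many eigenfunctions vanish; the corresponding problem on the sphere is open (see \cite{Agr}). Quadratic cones dividing harmonic polynomials were studied by Agranovsky and Krasnov \cite{AK}. The work of Mangoubi and Weller Weiser \cite{MW} shows that already one circular cone in $\R^3$ leads to delicate arithmetic. On general manifolds, Toth and Zelditch \cite{TZ} bounded from below the restrictions of most eigenfunctions to a hypersurface, under an asymmetry assumption and a condition on the geodesics that meet it.

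In this paper we answer the question at the level of densities, in every dimension $n\geq 3$ and with no assumption on the set.

\subsection{Rigidity of shared nodal sets}
Let $\cH_m$ be the space of real homogeneous harmonic polynomials of degree $m$ in $\R^n$, and let $\cH_{\le m}=\cH_0\oplus\dots\oplus\cH_m$. Then
\begin{equation}\label{dims}
D_m:=\dim\cH_m\sim\frac{2\,m^{n-2}}{(n-2)!},\qquad \dim\cH_{\le m}=\frac{2\,m^{n-1}}{(n-1)!}+O(m^{n-2}).
\end{equation}
A \emph{mirror system} is a finite, possibly empty, family of affine hyperplanes whose reflections generate a finite group.

\begin{Theorem}[Reflection rigidity]\label{t:main}
Let $n\geq3$ and let $Z$ be any subset of $\R^n$. Then the limit
\[
\delta(Z):=\lim_{m\to\infty}\frac{\dim\{v\in\cH_{\le m}\ :\ v=0\text{ on }Z\}}{\dim\cH_{\le m}}
\]
exists, and the following holds:
\begin{itemize}
\item[\rm(i)] $\delta(Z)>0$ if and only if $Z$ is contained in the union of a mirror system and of a real algebraic set of dimension at most $n-2$;
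\item[\rm(ii)] in this case $\delta(Z)=1/|W|$, where $W$ is the group generated by the reflections in the hyperplanes contained in the Zariski closure of $Z$.
\end{itemize}
\end{Theorem}

So the Schwarz reflection principle is the only way in which a hypersurface can be shared by a positive proportion of harmonic polynomials. The statement has the same shape as the conjecture of Agranovsky and Quinto \cite{AQ} on stationary sets, but it concerns different families of solutions and does not imply it.

Density zero does not mean finite dimension. If $u=\mathrm{Im}\,F(x_1+ix_2)$, the products $g(x_3,\dots,x_n)\,\mathrm{Im}\,F^k$ with $g$ harmonic give at least $c\,m^{n-2}$ independent elements of $\cH_{\le m}$ vanishing on $Z(u)$.

\subsection{Liouville theorem and ratios at singular points}
We call \emph{Coxeter polynomial} a nonzero multiple of the product of the equations of all the mirrors of a finite reflection group $W$. For a harmonic polynomial $u$, let $\mathcal L_\gamma(u)$ be the space of continuous entire solutions of $\mathrm{div}(u^2\nabla w)=0$, in the sense of \cite{TTV2,TTV3}, such that $|w(x)|\le C(1+|x|)^\gamma$.

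\begin{Theorem}[Liouville dichotomy]\label{t:liouville}
Let $n\geq3$ and let $u$ be a nonconstant harmonic polynomial. Then, as $\gamma\to\infty$:
\begin{itemize}
\item[\rm(i)] if $u$ is a Coxeter polynomial, $\ \dim\mathcal L_\gamma(u)=\dfrac{2\,\gamma^{n-1}}{|W|\,(n-1)!}+O(\gamma^{n-2})$;
\item[\rm(ii)] otherwise, $\ \dim\mathcal L_\gamma(u)=o(\gamma^{n-1})$.
\end{itemize}
\end{Theorem}

There is a local consequence for variable coefficients.

\begin{Corollary}[Ratios at a singular point]\label{c:local}
Let $n\geq3$ and let $A$ be symmetric, uniformly elliptic and Lipschitz continuous, with $A(0)=\mathbb I$. Let $u$ be a nontrivial solution of \eqref{equv} with $u(0)=0$, whose leading homogeneous polynomial at $0$ is not a Coxeter polynomial. Let $\mathcal S$ be the space of solutions $v$ with $Z(u)\subseteq Z(v)$, and let $\mathcal S^m$ be the subspace of those vanishing at $0$ to order greater than $m$. Then $\dim(\mathcal S/\mathcal S^m)=o(m^{n-1})$.
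\end{Corollary}

\subsection{Persistent nodal hypersurfaces on the sphere}
For cones the estimate holds in each degree separately.

\begin{Theorem}[Persistent hypersurfaces]\label{t:sphere}
Let $n\geq3$ and let $\Gamma$ be a $C^1$ hypersurface of $\Sp^{n-1}$, not necessarily closed, which is not contained in a finite union of great spheres. Then
\[
\dim\{Y\in\cH_m\ :\ Y=0\text{ on }\Gamma\}=o(D_m)\qquad\text{as }m\to\infty .
\]
\end{Theorem}

In particular, in any orthonormal basis of spherical harmonics, those vanishing on $\Gamma$ have density zero. Note that a positive proportion of the standard basis on $\Sp^2$ is exponentially small on a given parallel other than the equator. Any proof must therefore distinguish exact vanishing from exponential smallness.

\subsection{The Dirichlet problem with polynomial data}
Khavinson and Shapiro \cite{KS} conjectured that ellipsoids are the only bounded domains in which polynomial Dirichlet data always have polynomial harmonic extensions. Render \cite{Ren} proved this under a sign condition on the equation of the boundary. Lundberg and Render \cite{LR} proved it when the extension raises degrees by a bounded amount, and Khavinson and Stylianopoulos \cite{KSt} treated certain linear bounds in the plane. Our method allows any linear bound.

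\begin{Theorem}[Characterization of ellipsoids]\label{t:KS}
Let $n\geq3$ and let $\Omega\subset\R^n$ be a bounded domain, equal to the interior of its closure. Suppose that there is $K\geq1$ such that every polynomial of degree $k$ agrees on $\partial\Omega$ with a harmonic polynomial of degree at most $Kk$. Then $\Omega$ is an ellipsoid.
\end{Theorem}

\subsection{Strategy and limitations}
All these results reduce to counting the harmonic multiples of a polynomial $P$. When $P$ is homogeneous and irreducible, of degree $d\ge2$, the argument has four steps.
\begin{itemize}
\item[(i)] The semiclassical measure of a sequence of harmonic multiples of $P$ is invariant under reflection in $Z(P)$. This is the law of G\'erard and Leichtnam \cite{GL}; its use for density statements is in the spirit of \cite{TZ}.
\item[(ii)] The measure does not charge the great circles on which $P$ has simple roots, one of them non-real. This is where exact divisibility enters, and it is the main new point.
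\item[(iii)] If only real roots occur, real and complex reflection orbits coincide. Generic complex orbits are long, because orbits close to glancing rays are long.
\item[(iv)] A measure spread evenly along long orbits is locally small, and this forces density zero.
\end{itemize}
For a general $P$ we are left with perturbations of a mirror system, which we exclude by an elementary blow-up argument.

We stress what is not proved. We obtain no rate in the conical cas. We do not decide whether a cone in $\R^3$ containing no plane can be shared by infinitely many harmonic polynomials, which would require settling the questions in \cite{MW}. Finally, we treat only the weight $u^2$, and not the general powers $|u|^a$ of \cite{TTV3}.

\subsection{Structure of the paper}
Section \ref{s:prelim} contains the algebraic preliminaries and the statement of the main estimate, Theorem \ref{t:key}. Section \ref{s:cones} deals with homogeneous polynomials and Section \ref{s:noncones} with perturbations of mirror systems. The results stated above are proved in Section \ref{s:proofs}.

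\section{Harmonic multiples and mirror systems}\label{s:prelim}

We write $\cP$ for the ring of real polynomials, $\cP_{\le m}$ for those of degree at most $m$, $(P)$ for the ideal generated by $P$, and $\Sp=\Sp^{n-1}$. For homogeneous $P$ we set $\cN_m(P)=\cH_m\cap(P)$. We often use that
\begin{equation}\label{orth}
\int_{\Sp}Y q\,d\sigma=0\qquad\text{for }Y\in\cH_m,\quad q\in\cP_{\le m-1},
\end{equation}
and that a harmonic polynomial vanishes on a hyperplane if and only if it is odd under the corresponding reflection. We also use Murdoch's division lemma \cite{Mur}, in the form recalled in \cite{Vita}: \emph{if $u\neq0$ is a harmonic polynomial and $v\in\cP$ vanishes on $Z(u)$, then $u$ divides $v$.}

\begin{Definition}
A nonzero polynomial is of \emph{reflection type} if it is a constant times a product of affine functions defining the distinct hyperplanes of a mirror system. Nonzero constants are included.
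\end{Definition}

A finite group of isometries has a fixed point. Hence a polynomial of reflection type has a homogeneous translate.

\begin{Lemma}\label{l:mirror}
If $P$ is of reflection type, with group $W$, then
\[
\dim\big(\cH_{\le m}\cap(P)\big)=\frac1{|W|}\dim\cH_{\le m}+O(m^{n-2}).
\]
\end{Lemma}

\begin{proof}
We may assume $W\subset O(n)$. The space in question consists of the \emph{anti-invariant} elements of $\cH_{\le m}$, those with $v\circ g=\det(g)\,v$ for all $g\in W$. Its dimension is $|W|^{-1}\sum_g\det(g)\tr(g|\cH_{\le m})$. Moreover,
\[
\sum_{m\ge0}\tr(g|\cH_{\le m})\,t^m=\frac{1+t}{\det(\mathbb I-tg)} .
\]
For $g\neq\mathbb I$ the poles of this function lie on the unit circle and have order at most $n-1$. So the corresponding traces are $O(m^{n-2})$.
\end{proof}

The first step of the next proof is due to Brelot and Choquet \cite{BC}.

\begin{Lemma}\label{l:factor}
Let $P$ be homogeneous and let $\cN_m(P)\ne\{0\}$ for some $m$. Then either $P$ is of reflection type, or $P$ has a real homogeneous factor $G$ of degree at least two, which is irreducible over $\C$ and has a real zero where $\nabla G\neq0$.
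\end{Lemma}

\begin{proof}
Let $0\ne Y\in\cN_m(P)$. If $Y=GR$ with $G$ nonconstant, then \eqref{orth} gives $\int_{\Sp}GR^2=0$, so $G$ changes sign. In particular $P$ is squarefree. Each real irreducible factor is irreducible over $\C$, since otherwise it would be a multiple of $G_1\overline{G_1}$. It also has a nonsingular real zero, by \cite[Theorem 4.5.1]{BCR}.

It remains to consider the case in which all the factors are linear. Then $Y$ is anti-invariant under the group $W$ generated by the corresponding reflections, so it vanishes on all the $W$-images of the mirrors. These images are therefore finitely many. The group $W$ permutes their unit normals and fixes the orthogonal complement of the normals. Hence $W$ is finite.
\end{proof}

For Theorem \ref{t:KS} we need to allow a remainder of low degree. Given $P$ of degree $d$, let $\cM_m(P)\subset\cH_m$ be the space of the homogeneous parts of degree $m$ of those $v\in\cH_{\le m}$ which can be written as
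\begin{equation}\label{Mm}
v=P\mathcal R+f,\qquad \mathcal R,f\in\cP,\quad\deg f<m-d,
\end{equation}
where $\deg0=-\infty$. The space $\cM_m(P)$ does not change when $P$ is translated. If $P_d$ is the top homogeneous part of $P$, then
\begin{equation}\label{incl}
\cM_m(P)\subset\cN_m(P_d),\qquad \dim\big(\cH_{\le M}\cap(P)\big)\le\sum_{m\le M}\dim\cM_m(P).
\end{equation}

\begin{Theorem}\label{t:key}
Let $n\geq3$. If $P\in\cP\setminus\{0\}$ is not of reflection type, then
\[
\sum_{m\le M}\dim\cM_m(P)=o(M^{n-1})\qquad\text{as }M\to\infty.
\]
\end{Theorem}

\section{Conical nodal sets}\label{s:cones}

The aim of this section is the following result.

\begin{Proposition}\label{p:cone}
Let $n\geq3$ and let $P\neq0$ be homogeneous and not of reflection type. Then $\dim\cN_m(P)=o(D_m)$.
\end{Proposition}

By Lemma \ref{l:factor} we may replace $P$ with a factor. So we assume throughout this section that $P$ has degree $d\geq2$, is irreducible over $\C$, and has a nonsingular real zero. We set $\Gamma=Z(P)\cap\Sp$. We also complexify $\cH_m$ and $\cN_m=\cN_m(P)$, which does not change their dimensions. Norms and scalar products are those of $L^2(\Sp)$.

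\subsection{Semiclassical measures}
We use the semiclassical calculus on $\Sp$ as in \cite[Chapters 5, 11 and 14]{Zw}. Put
\[
\Lambda=\Big(-\Delta_{\Sp}+\tfrac{(n-2)^2}4\Big)^{1/2},\qquad h=\Big(m+\tfrac{n-2}2\Big)^{-1},
\]
so that $h\Lambda=1$ on $\cH_m$. We identify $S^*\Sp$ with the set of orthonormal pairs $(x,\xi)$. Let $\G$ be the Grassmannian of real $2$-planes in $\R^n$, with invariant probability measure $\lambda$. Let $\pi(x,\xi)=\mathrm{span}\{x,\xi\}\in\G$ for $\xi\ne0$.

Take $Y_k\in\cN_{m_k}$ with $\|Y_k\|=1$ and $m_k\to\infty$. Along a subsequence,
\[
\langle\Op_h(a)Y_k,Y_k\rangle\to\int a\,d\mu\qquad\text{for all }a\in C_c^\infty(T^*\Sp),
\]
where $\mu$ is a probability measure on $S^*\Sp$, invariant under the geodesic flow. We call such measures \emph{admissible}, and we write $\bar\mu=\pi_*\mu$. The index $k$ is omitted below.

We need operators that preserve $\cH_m$ exactly, and we get them by Weinstein's averaging \cite{Wei}. Fix $\beta\in C_c^\infty(0,\infty)$ with $\beta(1)=1$. For $b\in C^\infty(\G)$ set
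\[
\tilde b(x,\xi)=\beta(|\xi|)\,b(\pi(x,\xi)),\qquad B(b)=\frac1{2\pi}\int_0^{2\pi}e^{it\Lambda}\Op_h(\tilde b)\,e^{-it\Lambda}\,dt .
\]
The eigenvalues of $\Lambda$ differ by integers, so $B(b)\cH_m\subset\cH_m$. The symbol $\tilde b$ is invariant under the flow. By Egorov's theorem, $B(b)$ is a semiclassical pseudodifferential operator with principal symbol $\tilde b$ and microsupport in $\supp\tilde b$. On $\cH_m$ we have, in operator norm,
\[
B(1)=\mathbb I+O(h),\qquad B(b)B(b')=B(bb')+O(h),\qquad B(b)^*=B(\bar b)+O(h),
\]
and $\|B(b)\|\le\sup|b|+o(1)$. Conjugation by a rotation preserves the trace and rotates the principal symbol. Averaging over $SO(n)$, we obtain
\begin{equation}\label{szego}
D_m^{-1}\tr\big(B(b)|\cH_m\big)\to\int b\,d\lambda .
\end{equation}

\subsection{Real roots and the reflection law}
For a real or complex plane $E$, the \emph{roots} of $E$ are the projective zeros, real or complex, of the binary form $P|_E$. If $P(x)=0$ and $\nabla P(x)\cdot\nabla P(x)\ne0$, let $s_x$ be the linear reflection in $\nabla P(x)^\perp$. It fixes $x$, by Euler's identity.

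Let $E_0\in\G$ have a simple real root $x_0\in\Sp$. For $E$ close to $E_0$ there is a unique root $x(E)\in\Sp$ close to $x_0$, and we set $T(E)=s_{x(E)}E$.

\begin{Lemma}\label{l:refl}
There is a neighbourhood $U$ of $E_0$ on which $T$ is a diffeomorphism onto an open set, and such that $\bar\mu(T(V))=\bar\mu(V)$ for every Borel set $V\subset U$ and every admissible $\mu$.
\end{Lemma}

\begin{proof}
The hypersurface $\Sigma=\{(x,\xi)\in S^*\Sp: P(x)=0,\ \xi\cdot\nabla P(x)\neq0\}$ is transversal to the flow. Hence $\pi|_\Sigma$ is a local diffeomorphism, and in flow boxes $\mu=\mu_\Sigma\otimes dt$ for a measure $\mu_\Sigma$ on $\Sigma$. The map $T$ is induced by the involution $r(x,\xi)=(x,s_x\xi)$ of $\Sigma$. If $\pm\xi(E)$ are the unit vectors of $E$ orthogonal to $x(E)$, then
\[
\bar\mu(V)=2\pi\,\mu_\Sigma\big(\{(x(E),\pm\xi(E)):E\in V\}\big),
\]
and the same formula holds for $T(V)$. So it suffices to show that $\mu_\Sigma$ is invariant under $r$. This is the reflection law for the Dirichlet problem \cite{GL}, whose proof we recall.

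Take Fermi coordinates $(s,y)$ near a regular point of $\Gamma=\{s=0\}$, with dual variables $(\sigma,\eta)$. The principal symbol of $-h^2\Delta_{\Sp}$ is $p=\sigma^2+p_0(s,y,\eta)$. Let $a(s,y,\eta)$ be supported in a small neighbourhood of a point where $s=0$ and $p_0<1$, and let $A=a(s,y,hD_y)$, cut off to the coordinate patch. Both $Y$ and $AY$ vanish on $\{s=0\}$, so Green's formula gives
\[
\int_{\{s>0\}}\frac ih\,[-h^2\Delta_{\Sp},A]Y\;\overline Y=0 .
\]
Since $Y$ is localized in frequency, tangential operators act on it as ordinary pseudodifferential ones. By transversality, $\mu$ does not charge $\{s=0\}\cap\supp a$. In the limit we get $\int_{\{s>0\}}\{p,a\}\,d\mu=0$. Integrating along the flow, this becomes
\[
\int_{\Sigma\cap\{\sigma>0\}}a\,d\mu_\Sigma=\int_{\Sigma\cap\{\sigma<0\}}a\,d\mu_\Sigma .
\]
As $r$ acts by $(y,\eta,\sigma)\mapsto(y,\eta,-\sigma)$ and $a$ is arbitrary, the claim follows.
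\end{proof}

\subsection{Non-real roots}
The next lemma fails for sequences that are merely exponentially small on $\Gamma$.

\begin{Lemma}\label{l:complex}
Suppose that $E_0\in\G$ has $d$ distinct roots, not all real. Then $E_0$ has a neighbourhood $U$ such that $\bar\mu(U)=0$ for every admissible $\mu$.
\end{Lemma}

\begin{proof}
We split the proof into two steps.

\smallskip
Step 1: an exact identity. For $E$ in a small neighbourhood $U$ of $E_0$ the roots remain distinct. Isolating a pair of conjugate roots, we write
\[
P|_E=p_E\,q_E,
\]
where $p_E$ is a positive definite quadratic form on $E$, $q_E$ is a form of degree $d-2$, and both depend smoothly on $E$. Extend $q_E$ to $\R^n$ by orthogonal projection onto $E$, and expand it as $q_E(x)=\sum_{|\alpha|=d-2}b_\alpha(E)x^\alpha$. Given $0\le\chi\in C_c^\infty(U)$, define
\[
c(x,\xi)=\frac{\beta(|\xi|)\,\chi(E)}{p_E(x)},\qquad E=\pi(x,\xi).
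\]
Since $x\in E$, the operators $\sum_\alpha x^\alpha B(\chi b_\alpha)$ and $P\Op_h(c)$ have the same principal symbol. Therefore
\[
\sum_\alpha x^\alpha B(\chi b_\alpha)=P\Op_h(c)+hK,
\]
where $K$ is a pseudodifferential operator, bounded uniformly in $h$, with microsupport in $\supp\tilde\chi$.

Write $Y=PR$. The polynomial $x^\alpha R$ has degree $m-2$, while $B(\chi b_\alpha)Y\in\cH_m$. By \eqref{orth},
\begin{equation}\label{exact}
0=\sum_\alpha\langle B(\chi b_\alpha)Y,x^\alpha R\rangle=\langle\Op_h(c)Y,Y\rangle+h\langle KY,R\rangle .
\end{equation}
If the last term tends to zero, then $\int c\,d\mu=0$. As $\chi$ is arbitrary and $p_E>0$, this gives $\bar\mu(U)=0$.

\smallskip
Step 2: the remainder. We first show that
\begin{equation}\label{poly}
\|R\|\le Ch^{-C}.
\end{equation}
The polynomials of degree at most $m$ on $\Sp$ form a rotation invariant space of dimension $O(m^{n-1})$. Hence $\|R\|_{\infty}^2\le Cm^{n-1}\|R\|^2$. The set $\{|P|\le t\}\cap\Sp$ has measure at most $Ct^{\kappa}$, for some $\kappa>0$ depending on $P$. Taking for $t$ a suitable negative power of $m$, this set carries at most half of $\|R\|^2$. Outside it $|R|\le|Y|/t$, and \eqref{poly} follows.

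The great circles $E\cap\Sp$ with $E\in\supp\chi$ fill a compact set, and they meet $\Gamma$ transversally at regular points. Choose $\theta\in C^\infty(\Sp)$, $0\le\theta\le1$, equal to $1$ near this set and supported away from the singular points of $\Gamma$. Then $\|(1-\theta)KY\|=O(h^\infty)$. Since $Y=0$ on $\Gamma$, Hardy's inequality gives
\[
\|\theta R\|=\|\theta Y/P\|\le C\|Y\|_{H^1(\Sp)}\le C/h .
\]
Let $\vartheta_\eps=\vartheta(P/\eps)$, where $\vartheta\in C_c^\infty((-2,2);[0,1])$ equals $1$ on $[-1,1]$. On the support of $1-\vartheta_\eps$ we have $|R|\le|Y|/\eps$. Using \eqref{poly} for the part containing $1-\theta$, we find
\[
h|\langle KY,R\rangle|\le C\|\vartheta_\eps KY\|+Ch/\eps+O(h^\infty).
\]
Consequently
\[
\limsup_{h\to0}\,h|\langle KY,R\rangle|\le C\mu\big(\{|P|\le2\eps\}\cap\pi^{-1}(\supp\chi)\big)^{1/2},
\]
with $C$ independent of $\eps$. Each of our great circles meets $\Gamma$ in finitely many points, and $\mu$ is invariant under the flow. So the right hand side tends to zero with $\eps$.
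\end{proof}

\subsection{Generic orbits are long}
Let $\G_\C$ be the Grassmannian of complex $2$-planes in $\C^n$. We say that $E\in\G_\C$ is \emph{regular} if it has $d$ distinct roots and $\nabla P\cdot\nabla P\neq0$ at each of them. The \emph{neighbours} of a regular plane $E$ are the planes $s_xE$, where $x$ is a root of $E$. A \emph{chain} is a sequence of planes, each of which is a neighbour of the preceding one.

\begin{Lemma}\label{l:orbits}
Let $k\geq1$. For $\lambda$-almost every $E\in\G$, all the planes reached from $E$ by chains of at most $k$ steps are regular, and more than $k$ of them are distinct.
\end{Lemma}

\begin{proof}
Step 1: reduction to one example. Let $V\subset\mathbb P^{n-1}(\C)$ be the irreducible hypersurface defined by $P$. The function $\nabla P\cdot\nabla P$ does not vanish identically on $V$, because $P$ has a nonsingular real zero. Hence the regular planes form a nonempty Zariski open set.

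The incidence variety $\{(E,x)\in\G_\C\times V: x\subset E\}$ is a $\mathbb P^{n-2}$-bundle over $V$. It is irreducible and has the same dimension as $\G_\C$. The map $(E,x)\mapsto(s_xE,x)$ is a birational involution of it. It follows that the regular planes with a neighbour in a given proper subvariety of $\G_\C$ lie again in a proper subvariety. By induction there is a nonempty Zariski open set $\mathcal O_k$ from which all chains of at most $k$ steps consist of regular planes.

Locally on $\mathcal O_k$, the endpoints of these chains are given by finitely many holomorphic maps. The set where these maps take at most $k$ distinct values is thus an analytic subset of the connected manifold $\mathcal O_k$. A proper analytic subset meets the real form $\G$ in a null set, and $\G\setminus\mathcal O_k$ is null too. So it suffices to find one plane of $\mathcal O_k$ from which $k+1$ distinct planes are reached.

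\smallskip
Step 2: orbits close to a glancing ray. Here we use $n\geq3$. The regular part of $\Gamma$ is a nonempty hypersurface of positive dimension. It is not totally geodesic, since $P$ has no linear factor. Hence there are a regular point $x_0\in\Gamma$ and a unit vector $\xi_0$ tangent to $\Gamma$ at $x_0$ such that, after possibly changing the sign of $P$,
\[
\frac{d^2}{dt^2}\Big|_{t=0}P(x_0\cos t+\xi_0\sin t)>0 .
\]
Then $P$ is uniformly convex along short arcs of all the geodesics with initial data close to $(x_0,\xi_0)$.

Consider such a geodesic starting on $\Gamma$ with $\xi\cdot\nabla P(x)=-\eps$, where $\eps>0$ is small. It returns to $\Gamma$ after a time $O(\eps)$, with $0<\xi\cdot\nabla P\le C\eps$. After reflection we get data of the same kind, at distance $O(\eps)$ from the initial ones. If the initial data are close enough to $(x_0,\xi_0)$, we can repeat this $k+1$ times and obtain $k+1$ consecutive chords.

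The function $\xi_0\cdot x$ increases strictly along these chords, so their endpoints are all distinct. By convexity, each of their great circles meets $\Gamma$ at most twice near $x_0$. Hence the chords lie in distinct planes. The initial planes for which this construction works fill an open subset of $\G$, and such a set meets $\mathcal O_k$.
\end{proof}

\subsection{Proof of Proposition \ref{p:cone}}
Let $\Pi_m$ be the orthogonal projection of $\cH_m$ onto $\cN_m$. Choose a subsequence along which $\dim\cN_m/D_m$ tends to its upper limit $\delta$, and along which
\[
D_m^{-1}\tr\big(\Pi_mB(b)|\cH_m\big)\to\int b\,d\nu\qquad\text{for all }b\in C^\infty(\G).
\]
Then $\nu$ is a positive measure on $\G$ of total mass $\delta$.

\smallskip
Step 1: from admissible measures to $\nu$. We claim that, for every open set $U\subset\G$,
\begin{equation}\label{count}
\bar\mu(U)\le\eps\ \text{ for all admissible }\mu\qquad\Longrightarrow\qquad\nu\le\eps\lambda\ \text{ on }U .
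\end{equation}
Let $b\in C_c^\infty(U)$ be real, and let $b'\in C_c^\infty(U;[0,1])$ be equal to $1$ on $\supp b$. On $\cH_m$ we have $B(b)=B(b)B(b')+O(h)$. In terms of Hilbert--Schmidt norms on $\cH_m$, this gives
\[
\|B(b)\Pi_m\|_{HS}\le\|B(b)\|_{HS}\,\|B(b')\Pi_m\|+O(h)D_m^{1/2}.
\]
Choosing unit vectors of $\cN_m$ that attain the operator norm, we see that
\[
\limsup\|B(b')\Pi_m\|^2\le\sup_\mu\int (b')^2\,d\bar\mu\le\eps .
\]
Now square the previous inequality, divide by $D_m$ and use \eqref{szego}. We obtain $\int b^2\,d\nu\le\eps\int b^2\,d\lambda$, which proves \eqref{count}. Taking $U=\G$ and $\eps=1$, we get $\nu\le\lambda$.

\smallskip
Step 2: conclusion. Fix $k\geq1$ and let $E\in\G$ be as in Lemma \ref{l:orbits}. There are two possibilities.
\begin{itemize}
\item[(a)] Some chain of at most $k$ reflections at real roots leads from $E$ to a plane with a non-real root. By Lemmas \ref{l:refl} and \ref{l:complex}, $E$ has a neighbourhood $U$ with $\bar\mu(U)=0$ for every admissible $\mu$.
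\item[(b)] No such chain exists. Then every chain of at most $k$ steps from $E$ uses only real roots, and these chains reach $k+1$ distinct real planes. A small neighbourhood $U$ of $E$ has $k+1$ pairwise disjoint images under the corresponding compositions of maps $T$. By Lemma \ref{l:refl} they all have the same measure. So $\bar\mu(U)\le1/k$ for every admissible $\mu$.
\end{itemize}
By \eqref{count}, $\nu\le\lambda/k$ on an open set of full $\lambda$-measure. Since $\nu\le\lambda$, we conclude that $\delta\le1/k$. As $k$ is arbitrary, $\delta=0$.\qed

\begin{remark}
The reality of $P$ is essential. Take $P=(x_1+ix_2)-(x_1-ix_2)^2$. Give weight $4$ to $x_1+ix_2$, weight $2$ to $x_1-ix_2$, and weight $3$ to the other variables. The map $R\mapsto\Delta(PR)$ lowers the weighted degree by $2$. Counting dimensions, $P$ divides at least $c\,m^{n-1}$ independent complex harmonic polynomials of degree at most $m$.
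\end{remark}

\section{Perturbations of mirror systems}\label{s:noncones}

When the top homogeneous part of $P$ is of reflection type, we obtain a rate. By the example following Theorem \ref{t:main}, this rate is optimal.

\begin{Proposition}\label{p:noncone}
Let $n\geq3$. Suppose that the top homogeneous part $P_d$ of $P$ is of reflection type, and that no translate of $P$ is homogeneous. Then $\sum_{m\le M}\dim\cM_m(P)=O(M^{n-2})$.
\end{Proposition}

\subsection{The model problem along an edge}
Write the points of $\R^n$ as $(z,y)\in\R^2\times\R^{n-2}$, and identify $\R^2$ with $\C$.

\begin{Lemma}\label{l:edge}
Let $p(z)$ be a product of $N\geq2$ pairwise non-proportional real linear forms, whose reflections generate a finite group. Let $q(z)\neq0$ be a real form of degree $N-j$, with $2\le j\le N$. Let $\cV_\kappa$ be the space of all $Y=pR\in\cH_\kappa$ such that $qR$ is congruent modulo $p$ to a harmonic polynomial. Then $\dim\cV_\kappa=O(\kappa^{n-3})$.
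\end{Lemma}

\begin{proof}
In this proof subscripts of $Y$ and $\chi$ denote the degree in $z$, and congruences are modulo $p$. Let $Y=Y_l+Y_{l+1}+\dots$ belong to $\cV_\kappa$, with $Y_l\neq0$. Each $Y_i$ is divisible by $p$, and $\Delta_zY_{i+2}=-\Delta_yY_i$. In particular $Y_l$ is harmonic in $z$. Up to a constant there is at most one planar harmonic form $\phi=p\rho$ of degree $l$ divisible by $p$. So $Y_l=g(y)\phi(z)$, with $g$ homogeneous of degree $\kappa-l$. We claim that
\begin{equation}\label{gharm}
\Delta g=0 .
\end{equation}
Filtering $\cV_\kappa$ by $l$, the claim bounds $\dim\cV_\kappa$ by the dimension of the space of harmonic polynomials of degree at most $\kappa$ in $\R^{n-2}$. This dimension is $O(\kappa^{n-3})$.

Let $\chi\equiv qR$ be harmonic. The anti-invariant part of $\chi$ is harmonic and divisible by $p$, so we may subtract it. Then $\chi_i=0$ for $i<l-j$. Indeed, a lowest nonzero component of such a degree would be harmonic in $z$ and divisible by $p$, hence anti-invariant. Thus $\chi_{l-j}$ is harmonic in $z$, and $\chi_{l-j}\equiv g\,q\rho$. Solving for the components two degrees higher,
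\[
Y_{l+2}=-\frac{|z|^2\phi\,\Delta g}{4(l+1)}+Y',\qquad \chi_{l-j+2}=-\frac{|z|^2\Delta_y\chi_{l-j}}{4(l-j+1)}+\chi',
\]
where $Y'$ and $\chi'$ are harmonic in $z$, and $p$ divides $Y'$. The congruence $\chi_{l-j+2}\equiv qY_{l+2}/p$ now reads
\begin{equation}\label{cong}
\chi'-\frac{qY'}p\equiv c\,|z|^2q\rho\,\Delta g,\qquad c=\frac1{4(l-j+1)}-\frac1{4(l+1)}>0 .
\end{equation}

Suppose that $Y'\neq0$. The angle $\omega$ between any two of the lines $\{p=0\}$ satisfies $l\omega,(l+2)\omega\in\pi\mathbb Z$, so $\omega=\pi/2$. Hence $N=j=2$, $q$ is constant, $l$ is even, and we may assume $p=z_1z_2$. In this case $Y'=g_1(y)\,\mathrm{Im}\,z^{l+2}$. Restricting to the two axes, one checks that $Y'/p\equiv(l+2)\,g_1(y)\,\mathrm{Re}\,z^l$.

So in all cases the left hand side of \eqref{cong} is congruent to a polynomial which is harmonic in $z$. For fixed $y$ we can therefore write
\[
\psi=c\,\Delta g(y)\,|z|^2q\rho+pS,
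\]
where $\psi(z)$ is a harmonic form of degree $l-j+2$, and $S(z)$ is zero or a form of degree $l-j+2-N$. Multiply by $q\rho$, which has degree $l-j$, and integrate over the unit circle. The left hand side gives zero. The last term gives $\int\phi\,Sq$, which vanishes because $\deg(Sq)\le l-2j+2<l$. Hence $\Delta g(y)\int(q\rho)^2=0$, and \eqref{gharm} follows.
\end{proof}

\subsection{Proof of Proposition \ref{p:noncone}}
We may write $P_d=\prod_{\alpha\in\Phi}(\alpha\cdot x)$, with unit vectors $\alpha$. Let $H_\alpha=\alpha^\perp$, let $s_\alpha$ be the reflection in $H_\alpha$, and let $W$ be the group generated by these reflections.

If the homogeneous part $P_{d-1}$ is of the form $\partial_eP_d$, we translate $P$ so that $P_{d-1}=0$. Let $i\geq1$ be the smallest index with $Q:=P_{d-i}\neq0$. It exists because no translate of $P$ is homogeneous. By construction,
\begin{equation}\label{nottransl}
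Q\neq\partial_eP_d\qquad\text{for every }e\in\R^n .
\end{equation}
Let $\cV$ be the space of all harmonic polynomials $Y=P_dR$ such that
\begin{equation}\label{first}
QR\equiv\chi\pmod{P_d}\qquad\text{for some harmonic polynomial }\chi .
\end{equation}
Taking the homogeneous parts of degrees $m$ and $m-i$ in \eqref{Mm}, we see that $\cM_m(P)\subset\cV$. So it suffices to prove that $\dim(\cV\cap\cH_{\le M})=O(M^{n-2})$.

An \emph{edge} is the intersection of two distinct hyperplanes $H_\alpha$. For an edge $L$, let $N_L$ be the number of hyperplanes $H_\alpha$ containing it, and let $s_L$ be the least vanishing order of $Q$ at the points of $L$.

\smallskip
Case 1: $s_L\geq N_L-1$ for every edge $L$. We show that $\cV=\{0\}$. The restriction $p_\alpha$ of $P_d/(\alpha\cdot x)$ to $H_\alpha$ is a product of linear forms, vanishing to order $N_L-1$ on each edge $L\subset H_\alpha$. So $p_\alpha$ divides $Q|_{H_\alpha}$. Since $\deg Q\le d-1=\deg p_\alpha$, we have $Q=c_\alpha p_\alpha$ on $H_\alpha$ for a constant $c_\alpha$.

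Let $0\neq Y\in\cV$. On $H_\alpha$ we have $\partial_\alpha Y=p_\alpha R$, so \eqref{first} gives
\begin{equation}\label{onH}
\chi=c_\alpha\partial_\alpha Y\qquad\text{on }H_\alpha .
\end{equation}
Thus $\chi-c_\alpha\partial_\alpha Y$ is odd under $s_\alpha$, while $\partial_\alpha Y$ is even. It follows that $\chi+\chi\circ s_\alpha=2c_\alpha\partial_\alpha Y$.

The space $\{\partial_eY:e\in\R^n\}$ is invariant under $W$, and we have just shown that $\chi$ is anti-invariant modulo this space. Averaging over $W$, we get $\chi=\chi^-+\partial_eY$, with $\chi^-$ anti-invariant and $e\in\R^n$. Restricting to $H_\alpha$ and comparing with \eqref{onH},
\[
(c_\alpha-e\cdot\alpha)\,\partial_\alpha Y=0\qquad\text{on }H_\alpha .
\]
By uniqueness for the Cauchy problem, $\partial_\alpha Y$ does not vanish identically on $H_\alpha$. Hence $c_\alpha=e\cdot\alpha$ for all $\alpha$. Then $Q-\partial_eP_d$ vanishes on all the $d$ hyperplanes and has degree less than $d$. So it is zero, against \eqref{nottransl}.

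\smallskip
Case 2: $s:=s_L\le N-2$ for some edge $L$, where $N=N_L$. Choose $y_0\in L$ at which $Q$ vanishes to order exactly $s$, and which lies only on the $N$ hyperplanes containing $L$. Use coordinates $(z,y)\in L^\perp\times L$ centred at $y_0$. Then $P_d=p(z)\,F(z,y)$, where $p$ is the product of $N$ linear forms and $F(0)\neq0$. Since $Q$ vanishes to order at least $s$ along $L$, its lowest homogeneous part at $y_0$ is a nonzero form $q(z)$ of degree $s$.

Let $0\neq Y=P_dR\in\cV\cap\cH_{\le M}$, and let $Y_*=pR_*$ be its lowest homogeneous part at $y_0$, of degree $\kappa\le M$. The polynomial $\chi-QR$ is divisible by $p$, which is homogeneous about $y_0$. So each of its homogeneous parts at $y_0$ is divisible by $p$. The part of degree $\kappa-N+s$ shows that $qR_*/F(0)$ is congruent modulo $p$ to a harmonic polynomial. Hence $Y_*$ belongs to the space $\cV_\kappa$ of Lemma \ref{l:edge}, with $j=N-s\geq2$. Filtering by the vanishing order at $y_0$, we conclude that
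\[
\dim(\cV\cap\cH_{\le M})\le\sum_{\kappa\le M}\dim\cV_\kappa=O(M^{n-2}).
\]
This completes the proof.\qed

\section{Proofs of the main results}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{t:key}]
If $P_d$ is not of reflection type, the result follows from \eqref{incl} and Proposition \ref{p:cone}. Suppose that $P_d$ is of reflection type. Then no translate of $P$ is homogeneous, for otherwise $P$ would be a translate of $P_d$, and hence of reflection type. So Proposition \ref{p:noncone} applies.
\end{proof}

We shall use an elementary fact about ideals. Let $I\subset\cP$ be a nonzero ideal, and let $P$ be the greatest common divisor of its elements. Then $I=PI'$, where the elements of the ideal $I'$ have no common factor. Hence $\cP/I'$ is zero or has Krull dimension at most $n-2$. In particular, the real zero set $X$ of $I'$ has dimension at most $n-2$, and
\begin{equation}\label{codim}
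\dim\frac{(P)\cap\cP_{\le m}}{I\cap\cP_{\le m}}=O(m^{n-2}).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $I$ be the ideal of the polynomials vanishing on $Z$. If $I=\{0\}$, then $\delta(Z)=0$ and $Z$ lies in no proper algebraic set. Otherwise let $P$ and $X$ be as above, so that $Z\subset Z(P)\cup X$. By \eqref{codim}, the dimensions of $\cH_{\le m}\cap I$ and $\cH_{\le m}\cap(P)$ differ by $O(m^{n-2})$.

If $P$ is not of reflection type, \eqref{incl} and Theorem \ref{t:key} give $\delta(Z)=0$. If it is, Lemma \ref{l:mirror} gives $\delta(Z)=1/|W|$, and $Z$ is contained in a set as in (i). A hyperplane lies in the Zariski closure of $Z$ exactly when its equation divides $P$, so $W$ is the group described in (ii).

Finally, suppose that $Z\subset Z(P_0)\cup X_0$, with $P_0$ of reflection type and $X_0$ algebraic of dimension at most $n-2$. Then $P$ divides $P_0g$ for every $g$ vanishing on $X_0$, and these polynomials $g$ have no common factor. So $P$ divides $P_0$, and it is of reflection type.
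\end{proof}

\begin{proof}[Proof of Theorem \ref{t:liouville}]
Let $d=\deg u$ and $w\in\mathcal L_\gamma(u)$. By \cite[Proposition 3.9]{TTV2}, the product of $u$ with a continuous solution is harmonic. Having polynomial growth, $uw$ is a polynomial. By Murdoch's lemma $w$ is a polynomial, of degree at most $\gamma$. Conversely, if $w$ is a polynomial and $uw$ is harmonic, then $\mathrm{div}(u^2\nabla w)=u\Delta(uw)=0$. Hence
\[
\dim\mathcal L_\gamma(u)=\dim\big(\cH_{\le\lfloor\gamma\rfloor+d}\cap(u)\big).
\]
A harmonic polynomial of reflection type is anti-invariant, so it vanishes on all the mirrors of its group. It is therefore a Coxeter polynomial. The result now follows from Lemma \ref{l:mirror}, \eqref{incl} and Theorem \ref{t:key}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:local}]
By \cite{GarLin,Han}, every nontrivial solution $v$ has a finite vanishing order $k$ at $0$, and $r^{-k}v(r\,\cdot)$ converges locally uniformly to a nonzero $Y\in\cH_k$ as $r\to0$. Let $P$ be the polynomial obtained in this way from $u$. It changes sign near each of its zeros, so these zeros are limits of zeros of the rescalings of $u$. If $v\in\mathcal S$, it follows that $Z(P)\subset Z(Y)$. By Murdoch's lemma, $Y\in\cN_k(P)$. Therefore
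\[
\dim(\mathcal S/\mathcal S^m)\le\sum_{k\le m}\dim\cN_k(P).
\]
Since $P$ is harmonic and is not a Coxeter polynomial, it is not of reflection type. Proposition \ref{p:cone} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sphere}]
Let $I$ be the ideal of the cone over $\Gamma$. We may assume $I\neq\{0\}$. The greatest common divisor $P$ of $I$ is homogeneous. No relatively open piece of the cone is contained in $X$, so $P$ vanishes on $\Gamma$ by continuity. By assumption, $P$ is then not a product of linear forms. Every $Y\in\cH_m$ vanishing on $\Gamma$ belongs to $\cN_m(P)$, and we apply Proposition \ref{p:cone}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:KS}]
The ideal $I$ of $\partial\Omega$ is nonzero, since it contains the difference between $|x|^2$ and its harmonic extension. Let $P$ and $X$ be as above, and let $d=\deg P$. Every ball centred on $\partial\Omega$ meets both $\Omega$ and its exterior, and $X$ does not disconnect a ball. So $\partial\Omega\setminus X$ is dense in $\partial\Omega$. Hence $P=0$ on $\partial\Omega$ and $I=(P)$.

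The domain $\Omega$ contains a component of $\{P\neq0\}$, which must be bounded. Therefore no translate of $P$ is homogeneous, and $P$ is not of reflection type.

Let $\mathcal E_k$ be the space of harmonic polynomials congruent modulo $P$ to an element of $\cP_{\le k}$. By assumption,
\[
\dim\mathcal E_k\geq\dim\cP_{\le k}-\dim\cP_{\le k-d}=\frac{d\,k^{n-1}}{(n-1)!}+O(k^{n-2}).
\]
By uniqueness for the Dirichlet problem, $\mathcal E_k\subset\cH_{\le Kk}$. An element of $\mathcal E_k$ of degree $m>k+d$ has the form \eqref{Mm}, so its top part lies in $\cM_m(P)$. By \eqref{dims} and Theorem \ref{t:key},
\[
\dim\mathcal E_k\le\dim\cH_{\le k+d}+\sum_{m\le Kk}\dim\cM_m(P)=\frac{2\,k^{n-1}}{(n-1)!}+o(k^{n-1}).
\]
Thus $d\le2$. Since $\{P\neq0\}$ has a bounded component, $Z(P)$ is an ellipsoid, and $\Omega$ is its interior.
\end{proof}

\end{document}
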